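\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Uppers to zero and the Zariski topology]
{Uppers to zero and the Zariski topology\\ of schemes over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
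We prove R. Wiegand's conjecture that the prime spectrum of every two-dimensional domain finitely generated over $\ZZ$ is order-isomorphic to $\Spec(\ZZ[X])$. We then show that projective schemes behave in the opposite way: every homeomorphism between normal integral schemes of dimension at least two, projective and flat over $\ZZ$, is induced by a unique isomorphism. In particular, the projective line over $\ZZ$, as a partially ordered set, has automorphism group $\mathrm{PGL}_2(\ZZ)$. Both proofs specialize a linear upper to zero whose content avoids a prescribed set of primes.
\end{abstract}

\maketitle

\section{Introduction and background results}

Let $D$ be an integral domain and let $X$ be an indeterminate. An \emph{upper to zero} is a nonzero prime of $D[X]$ that contracts to $(0)$ in $D$. To a set $\Delta$ of primes of $D$ one attaches the multiplicative set
$$
\cS(\Delta):=D[X]\setminus\bigcup\{P[X]\mid P\in\Delta\}
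$$
of the polynomials whose content lies in no member of $\Delta$. Chang and Fontana \cite[Section 2]{cf} showed that these sets encode the localizing systems of finite type on $D$, and used them to read properties of $D$ from the uppers to zero.

Pencils can be described in the same language. For nonzero $f,g\in D$, there is a unique upper to zero containing $f+Xg$. Its zero set is the graph of $-f/g$, and the specializations $f+\lambda g$ form a \emph{pencil}. If $f+Xg\in\cS(\Delta)$ and $g$ belongs to every prime in $\Delta$, then \emph{every} specialization avoids $\Delta$. Thus $\lambda$ remains free for other purposes.

An \emph{arithmetic scheme} is an integral scheme $\cY$ that is projective and flat over $\ZZ$; it is an \emph{arithmetic surface} if $\dim\cY=2$. We write $Y$ for its generic fiber. Closed subsets carry the reduced structure, a \emph{curve} is an irreducible closed subset of dimension one, and ``almost all'' means all but finitely many. An irreducible closed subset of $\cY$ is \emph{horizontal} if it meets $Y$, and \emph{vertical} otherwise. The horizontal curves are the closures of the closed points of $Y$. Every closed point of $\cY$ lies on a horizontal curve meeting any given nonempty open subset of $Y$.

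Suppose that $\cY$ is normal, with function field $F$, and let $K$ be the algebraic closure of $\QQ$ in $F$. Then $Y$ is a normal, geometrically integral, projective $K$-variety. The fibers $\cY_v$ of $\cY\to\Spec(\cO_K)$ over the nonzero primes $v$ are connected, and almost all are irreducible.

For Noetherian schemes, a homeomorphism is the same thing as an isomorphism of the sets of points ordered by specialization. R. Wiegand \cite{w86} considered the following conditions on a partially ordered set $U$.
\begin{enumerate}
\item[(W1)] $U$ is countable and has a unique minimal element.
\item[(W2)] $U$ has dimension two.
\item[(W3)] Infinitely many elements lie above each element of height one.
\item[(W4)] Only finitely many elements lie above two distinct elements of height one.
\item[(W5)] Given finite sets $S$ and $T$ of elements of height one and two, respectively, there is an element $w$ of height one, below all members of $T$, such that every element lying above both $w$ and a member of $S$ belongs to $T$.
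\end{enumerate}

Besides the theorems of Bertini, Chebotarev and Mordell--Weil, we will use the following known facts.

\begin{lemma}\label{known}
\begin{enumerate}
\item \emph{(Wiegand \cite{w86}.)} Any two partially ordered sets satisfying \emph{(W1)--(W5)} are isomorphic. These conditions hold for $\Spec(\ZZ[X])$, and for the spectrum of every two-dimensional domain finitely generated over a finite field.

\item \emph{(Hilbert; see \cite[Chapter 9]{lang}.)} If $Z$ is an integral curve over $\QQ$ and $Z\to\PP^1_\QQ$ is finite, then the fiber over $\lambda$ is a single point for infinitely many $\lambda\in\ZZ$.

\item \emph{(Bogomolov \cite{bog}.)} Let $G$ be an abelian variety over a number field $L$ and let $\ell$ be a prime. For some $c\geq1$, an element of $\Gal(\overline L/L)$ acts on the $\ell$-adic Tate module of $G$ as multiplication by $1+\ell^c$. The same is clear for $G=\Gm$.

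\item \emph{(Moret-Bailly \cite[II, Th\'eor\`eme 1.3]{mb}.)} Let $V$ be a smooth, geometrically connected variety over a number field $K$. For $v$ in a finite set of primes, let $L_v/K_v$ be a finite Galois extension and let $\Omega_v\subseteq V(L_v)$ be nonempty, open and Galois stable. Then $V$ has a closed point all of whose $\overline{K_v}$-points lie in $\Omega_v$, for each of these $v$.

\item \emph{(Enriques--Severi--Zariski; see \cite[Expos\'e XII]{sga}.)} Let $V$ be a normal projective variety of dimension $d\geq2$ in characteristic zero, and let $H$ be a Weil divisor on $V$. Let $Z$ be cut out on $V$ by $d-1$ general hypersurfaces, each of sufficiently large degree given the previous ones. Then $H^0(V,\cO(H))\to H^0(Z,\cO(H)|_Z)$ is surjective.

\item \emph{(See \cite[Chapter III]{baer}.)} Let $\varphi$ be a bijection between the projective spaces of two vector spaces of dimension at least three, possibly infinite, over possibly different fields. If $\varphi$ and $\varphi^{-1}$ preserve collinearity, then $\varphi$ is induced by a semilinear bijection, which is unique up to a scalar.
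\end{enumerate}
\end{lemma}

Wiegand conjectured that \emph{every} two-dimensional domain finitely generated over $\ZZ$ has spectrum isomorphic to $\Spec(\ZZ[X])$ (see \cite{w86} and the survey \cite{ww}). In characteristic zero he proved this for polynomial rings over orders in number fields. Li and S. Wiegand \cite{lw98} and Saydam and S. Wiegand \cite{sw} extended it to birational extensions of such rings. As far as we know, the general case has remained open. We prove it in Theorem \ref{conj}.

Li and S. Wiegand \cite{lw97} also found that (W5) fails for the projective line over $\ZZ$, and the structure of that ordered set was studied further in \cite{ar,ce}. We show that the difference is as large as it can be: a normal arithmetic scheme of dimension at least two is completely determined by its topological space (Theorem \ref{rigid}). The closest earlier result is due to Koll\'ar, Lieblich, Olsson and Sawin \cite{klos}. They reconstruct a normal projective variety in characteristic zero from its topology when the dimension is at least four, or at least three over a finitely generated field, or at least two over an uncountable field. This does not reach the generic fibers of arithmetic schemes of dimension two or three. Our proof covers all dimensions and does not use their theorem. It follows \cite{klos} and Bogomolov--Tschinkel \cite{bt} in passing from linear equivalence to the function field by projective geometry. The new step, Lemma \ref{pencil}, recognizes a pencil from the congruences among its members.

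\section{Uppers to zero and affine spectra}

In (W5) one looks for a prime of height one that passes through $T$ and avoids all the other points of a given closed set. We first solve this problem on a projective surface. The use of torsion Picard groups in the second step of the proof is well known (cf. \cite{w78,mb,gll}). For irreducibility theorems of a different kind, see \cite{ch}.

\begin{theorem}\label{curves}
Let $\cY$ be an arithmetic surface and let $C$ be a proper closed subset of $\cY$. Let $T$ be a finite set of closed points that meets every vertical curve contained in $C$. Then there are infinitely many horizontal curves $W$ such that $T\subseteq W$ and $W\cap C\subseteq T$.
\end{theorem}

\begin{proof}
Write $\cY=\Proj(D)$, where $D$ is a graded domain generated over $\ZZ$ by finitely many elements of degree one.

\emph{Step 1. Enlarging $C$.} Choose a nonzero form $h$ of positive degree with $V(h)\cap T=\emptyset$. Only finitely many fibers of $\cY\to\Spec(\ZZ)$ contain a component of $V(h)$. On each component of each of these fibers, choose a closed point outside $T$. Add to $C$ the chosen points, the set $T$, and the horizontal components of $V(h)$. No vertical curve has been added, so the hypothesis still holds.

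Set $\Delta:=C\setminus T$. Now \emph{every vertical curve of $\cY$ meets $\Delta$}. This is clear for the curves in the fibers just considered. Any other vertical curve meets $V(h)$, being projective, and it does so on a horizontal component.

\emph{Step 2. There is a form $f$ of positive degree with $V(f)\cap C=T$.} Let $\widetilde C$ be the normalization of $C$ and let $\widetilde T$ be the preimage of $T$. A component of $\widetilde C$ is the spectrum of a finite field, the spectrum of a ring of integers, or a smooth projective curve over a finite field.

We claim that, on each component, some $\cO(n)$ with $n>0$ has a section whose zeros are exactly the points of $\widetilde T$. In the first two cases this follows from the finiteness of the Picard group. In the third case, the points of $\widetilde T$ on the component form a divisor $E$, which is nonzero by hypothesis. Some positive multiples of $E$ and of $\cO(1)$ have the same degree, and the group of classes of degree zero is finite. The claim follows. Taking powers, we obtain $s\in H^0(\widetilde C,\cO(n))$ with zero set $\widetilde T$.

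Let $N\subseteq C$ and $\widetilde N\subseteq\widetilde C$ be the subschemes defined by the conductor. They are spectra of finite rings. Trivialize $\cO(1)$ on $N$. A suitable power of $s|_{\widetilde N}$ equals $0$ on the local factors over $T$ and $1$ on the others, so it comes from $N$. Hence the same power of $s$ descends to $C$. A further power lifts to the required form $f\in D$.

\emph{Step 3. Specializing an upper to zero.} No component of $V(f)$ lies in $C$. By prime avoidance, there is a form $g$ of positive degree that vanishes on $C$ but on no component of $V(f)$. After taking powers, we may assume that $f$ and $g$ have the same degree.

Then $f+Xg\in\cS(\Delta)$, and $g$ lies in every member of $\Delta$. Thus $V(f+\lambda g)\cap C=T$ for all $\lambda\in\ZZ$. By Step 1, $V(f+\lambda g)$ contains no vertical curve.

Since $f$ and $g$ have no common zero on $Y$, the function $-f/g$ defines a finite morphism $Y\to\PP^1_\QQ$. By Lemma \ref{known} (2), its fiber $V(f+\lambda g)\cap Y$ is a single point for infinitely many $\lambda\in\ZZ$. For these $\lambda$ the set $V(f+\lambda g)$, which has pure codimension one, is a horizontal curve. Different values of $\lambda$ give different curves.
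\end{proof}

\begin{theorem}\label{conj}
Let $R$ be a two-dimensional integral domain that is finitely generated as a $\ZZ$-algebra. Then $\Spec(R)$ is order-isomorphic to $\Spec(\ZZ[X])$.
\end{theorem}

\begin{proof}
By Lemma \ref{known} (1), we may assume that $R$ has characteristic zero, and it suffices to check (W1)--(W5). The first four conditions hold because $R$ is a countable Noetherian Jacobson domain in which all maximal chains of primes have length two.

Let $S$ and $T$ be as in (W5). Embed $\Spec(R)$ in an affine space over $\ZZ$, and let $\cY$ be its projective closure. Let $C\subseteq\cY$ be the union of the closures of the members of $S$. A vertical curve of $\cY$ is projective, so it is not contained in $\Spec(R)$. For each vertical curve in $C$, add to $T$ one of its points outside $\Spec(R)$, and call the resulting set $T^+$.

Theorem \ref{curves} gives infinitely many curves $W$ with $T^+\subseteq W$ and $W\cap C\subseteq T^+$. Almost all of them meet $\Spec(R)$. Since $T^+\cap\Spec(R)=T$, the generic point of any such curve is the required prime $w$.
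\end{proof}

We also obtain the exact form of (W5) on the projective line, a question considered in \cite{lw97,ar,ce}.

\begin{corollary}
Let $C$ be a finite union of curves in $\PP^1_\ZZ$ and let $T$ be a finite set of closed points. The following statements are equivalent:
\begin{enumerate}
\item[(i)] Some horizontal curve $W$ satisfies $T\subseteq W$ and $W\cap C\subseteq T$.
\item[(ii)] Infinitely many horizontal curves do so.
\item[(iii)] $T$ meets every vertical curve contained in $C$.
\end{enumerate}
\end{corollary}

\begin{proof}
(iii)$\Rightarrow$(ii) is Theorem \ref{curves}, and (ii)$\Rightarrow$(i) is trivial. For (i)$\Rightarrow$(iii), note that each vertical curve is a whole fiber, so it meets $W$.
\end{proof}

This failure of (W5) makes the fibers visible in the topology. For a closed subset $A\subseteq Y$ with closure $\overline A$ in a normal arithmetic scheme $\cY$, set $A(v):=\overline A\cap\cY_v$. If $A$ is finite, $\deg A$ denotes its number of geometric points over $K$. Objects attached to a second scheme $\cY'$ carry a prime.

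\begin{corollary}\label{fibers}
Let $\Phi:\cY\to\cY'$ be a homeomorphism between normal arithmetic schemes of dimension at least two.
\begin{enumerate}
\item[(a)] $\Phi(Y)=Y'$.
\item[(b)] There is a bijection $v\mapsto v'$ between the primes of $K$ and those of $K'$ such that $\Phi(\cY_v)=\cY'_{v'}$. In particular, $\Phi(A(v))=(\Phi A)(v')$.
\item[(c)] $\deg\Phi(A)=\deg A$ for every finite set $A$ of closed points of $Y$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) We first show that a homeomorphism $\Theta:\cZ\to\cZ'$ between arithmetic surfaces, not necessarily normal, preserves horizontal curves. Take the irreducible fibers of the normalization of $\cZ$ over its ring of constants. Their images are infinitely many vertical curves $\Gamma\subseteq\cZ$, and each $\Gamma$ meets every horizontal curve. Hence a closed point outside $\Gamma$ lies on only finitely many curves disjoint from $\Gamma$. By Theorem \ref{curves}, a horizontal curve never has this property. So all the $\Theta(\Gamma)$ are vertical. If $W$ is horizontal, then $\Theta(W)$ meets all of them, whereas a vertical curve meets only finitely many vertical curves. Thus $\Theta(W)$ is horizontal.

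Now let $W$ be a horizontal curve of $\cY$. Choose two closed points of $\cY$ whose images under $\Phi$ have different residue characteristics, and a horizontal curve through each of them. The generic points of these three curves lie on a curve of $Y$, whose closure $\cZ$ is an arithmetic surface. The set $\Phi(\cZ)$ is not vertical, so it is an arithmetic surface too. By the first paragraph, $\Phi(W)$ is horizontal. The same holds for $\Phi^{-1}$. Since an irreducible closed set is horizontal if and only if it contains a horizontal curve, (a) follows.

(b) The sets $\cY_v$ are the maximal connected finite unions of vertical prime divisors.

(c) Let $P$ be a closed point of $Y$. Then $P(v)$ has at most $\deg P$ points. Equality holds for almost all the primes $v$ that split completely in the residue field of $P$, and there are infinitely many of these. So $\deg P=\max_v|P(v)|$, and (b) applies.
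\end{proof}

\section{Pencils and projective schemes}

\begin{theorem}\label{rigid}
Let $\cY$ and $\cY'$ be normal arithmetic schemes of dimension at least two. Every homeomorphism $\Phi:\cY\to\cY'$ is induced by a unique isomorphism of schemes.
\end{theorem}

We keep this notation throughout the section, set $d:=\dim Y\geq1$, and extend $\Phi$ linearly to the Weil divisors of $Y$. The proof needs three lemmas. The first is a variant of the congruence subgroup theorems of Chevalley \cite{chev} and Serre \cite{serre}, proved by the usual Kummer argument. Groups are written additively in it.

\begin{lemma}\label{sieve}
Let $L$ be a number field. Let $M=G(L)$ for an abelian variety $G$ over $L$, or let $G=\Gm$ and let $M$ be a group of $S$-units of $L$, with $S$ finite. Let $\Sigma$ be a set of primes of $L$, of good reduction and outside $S$ respectively, containing almost all primes of degree one. For every $m\geq1$, there is a finite set $T\subseteq\Sigma$ such that each element of $M$ reducing to $0$ at all primes of $T$ belongs to $mM$.
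\end{lemma}

\begin{proof}
We may assume that $m=\ell^a$ with $\ell$ prime. Fix $w_0\in\Sigma$ not dividing $\ell$, with residue field $k_0$. Enlarging $a$, we may assume that $\ell^aG(k_0)$ has order prime to $\ell$. Let $\sigma\in\Gal(\overline L/L)$ act on the Tate module as $1+\ell^c$ (Lemma \ref{known} (3)), and set $n:=a+c$.

Let $L_1:=L(G[\ell^n])$, and let $L_2$ be obtained from $L_1$ by adjoining all $\ell^n$-division points of elements of $M$. Since $M$ is finitely generated, $L_2/L$ is a finite Galois extension. By Chebotarev's theorem, each $\tau\in\Gal(L_2/L_1)$ is a Frobenius element over some unramified prime $w_\tau\in\Sigma$ not dividing $\ell$. Let $T$ consist of $w_0$ and the $w_\tau$.

Suppose that $\gamma\in M$ reduces to $0$ on $T$, and write $\gamma=\ell^n\beta$. At a prime over $w_\tau$ with Frobenius element $\tau$, the reduction of $\beta$ is killed by $\ell^n$. It is therefore the reduction of a point of $G[\ell^n]$, which $\tau$ fixes. So the torsion point $\tau\beta-\beta$ reduces to $0$, and hence is $0$. Thus $\beta\in G(L_1)$.

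Consider the cocycle $\xi(\rho):=\rho\beta-\beta\in G[\ell^n]$ on $\Gal(L_1/L)$. The image of $\sigma$ in this group is central, so
$$
\ell^c\xi(\rho)=(\sigma-1)\xi(\rho)=(\rho-1)\xi(\sigma).
$$
Therefore $\beta_1:=\ell^c\beta-\xi(\sigma)$ belongs to $G(L)$. As $\ell^n\beta_1=\ell^c\gamma$, we have $\beta_1\in M$, and $\gamma-\ell^a\beta_1$ is killed by $\ell^c$. The reduction of this element at $w_0$ lies in $\ell^aG(k_0)$, so it is $0$. Since $\ell$-power torsion injects under reduction at $w_0$, we conclude that $\gamma=\ell^a\beta_1$.
\end{proof}

We now specialize an upper to zero once more. This time the freedom in the parameter is used to imitate one member of the pencil at some primes and another member at other primes, while always avoiding a third member.

\begin{lemma}\label{pencil}
Let $Z\subseteq Y$ be a curve such that $Z':=\Phi(Z)$ is smooth and geometrically connected over $K'$. Let $h:Z\to\PP^1_K$ be a finite $K$-morphism of degree $n$. Then there is a $K'$-morphism $h':Z'\to\PP^1_{K'}$ of degree $n$ such that, for every $c\in\PP^1(K)$, the set $\Phi(h^{-1}(c))$ is the fiber of $h'$ over a point $c'\in\PP^1(K')$.
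\end{lemma}

\begin{proof}
Set $A_c:=h^{-1}(c)$, and regard $A'_c:=\Phi(A_c)$ as a reduced divisor on $Z'$. By Corollary \ref{fibers} (c), we have $\deg A'_c=\deg A_c\leq n$. Call $c$ \emph{full} if equality holds. Almost all $c$ are full.

Fix three distinct points of $\PP^1(K)$, the first two of them full, and choose the coordinate so that they are $0,1,\infty$. Choose a finite set $S$ of primes of $K$ with the following two properties. Outside $S$, the map $h$ extends to a finite morphism from the closure of $Z$ to the projective line. For $v\notin S$, the closure of $Z'$ is smooth over $v'$, with geometrically connected fiber. By going-down, $A_c(v)$ is the whole preimage of the reduction of $c$ when $v\notin S$. Applying $\Phi$, we obtain for $v\notin S$:
\begin{equation}\label{cong}
A'_b(v')=A'_c(v')\ \text{ if } b\equiv c \!\!\pmod v,\qquad
A'_b(v')\cap A'_c(v')=\emptyset\ \text{ otherwise}.
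\end{equation}

Let $L/K'$ be a finite Galois extension over which all geometric points of $A'_0$, $A'_1$ and $A'_\infty$ are rational. Let $\Sigma$ be the set of the $v\notin S$ such that $A'_0(v')$ and $A'_1(v')$ both have $n$ points. Almost every prime of $L$ of degree one lies over some $v'$ with $v\in\Sigma$.

Let $M$ be one of the groups in Lemma \ref{sieve}, to be specified below, and let $m\geq1$. Applying that lemma twice, we find disjoint nonempty finite sets $T_0,T_1\subseteq\Sigma$ with this property, for $i=0,1$: an element of $M$ lies in $mM$ if it reduces to $0$ at all primes of $L$ over the $v'$ with $v\in T_i$. Choose $\lambda\in\cO_K$ with $\lambda\equiv i\pmod v$ for $v\in T_i$. By \eqref{cong}, the set $A'_\lambda(v')=A'_i(v')$ has $n$ points for $v\in T_i$. So $\lambda$ is full, no multiplicities occur in the reduction, and
\begin{equation}\label{same}
\text{the divisors $A'_\lambda$ and $A'_i$ have the same reduction at $v'$, for } v\in T_i.
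\end{equation}

\emph{Step 1. The divisors $A'_0$ and $A'_1$ are linearly equivalent.} Take $M=J(L)$, where $J$ is the Jacobian of $Z'$. By \eqref{same}, the classes of $A'_\lambda-A'_0$ and of $A'_1-A'_\lambda$ lie in $mM$. So the class of $A'_1-A'_0$ lies in $mM$ for every $m$, and it vanishes because $M$ is finitely generated. The claim follows, since $\Pic(Z')\to\Pic(Z'_L)$ is injective.

This argument applies to any two full values. Hence, for each full $c$, there is a function $h_c$ on $Z'$ with divisor $A'_c-A'_0$.

\emph{Step 2. The function $h_1$ is constant on $A'_\infty$.} Let $q,r\in Z'(L)$ be two geometric points of $A'_\infty$. For full $c\in\cO_K$, set
$$
u_c:=h_c(q)/h_c(r)\in L^\times.
$$
This does not depend on the scaling of $h_c$. Given $v\notin S$, scale $h_c$ so that it is a unit at the generic point of the fiber $Z'(v')$. Near that fiber, its divisor is then the closure of $A'_c-A'_0$. By \eqref{cong}, this closure misses $A'_\infty(v')$, because $c$ and $0$ are not congruent to $\infty$. So $u_c$ is a unit at the primes over $v'$. Thus all the $u_c$ lie in one group $M$, namely the group of the elements of $L^\times$ that are units outside the primes over $\{v'\mid v\in S\}$.

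Use this group $M$ to choose $T_0$, $T_1$ and $\lambda$. For $v\in T_0$, the reduction of the scaled function $h_\lambda$ has trivial divisor by \eqref{same}, so it is constant. Hence $u_\lambda\equiv1$ at the primes over $v'$. For $v\in T_1$, the same reasoning applied to $h_1/h_\lambda$ gives $u_1/u_\lambda\equiv1$. Therefore $u_1$ is an $m$-th power in $M$ for every $m$, and so $u_1=1$. The common value of $h_1$ on $A'_\infty$ is Galois invariant, so it belongs to $K'$.

\emph{Step 3. Conclusion.} Set $h':=h_1$. It has degree $n$ and, up to a scalar, depends only on the first two of the three chosen points. Letting the third point vary, we see that each $A'_c$ lies in the fiber of $h'$ over some $c'\in\PP^1(K')$. If $c$ is full, then $A'_c$ is the whole fiber, by degrees.

Let $c$ be arbitrary, and suppose that a closed point $P\in Z\setminus A_c$ satisfies $h'(\Phi P)=c'$. Choose $v\notin S$ such that $P(v)\cap A_c(v)=\emptyset$ and $h'$ extends to a finite morphism over $v'$. Choose a full $b\equiv c\pmod v$. Then $A'_b(v')=A'_c(v')$ by \eqref{cong}, so $b'\equiv c'\pmod{v'}$. Since $A'_b$ is a whole fiber, $A'_b(v')$ is the whole preimage of the reduction of $c'$. It therefore contains $(\Phi P)(v')$. Hence $\emptyset\neq P(v)\subseteq A_b(v)=A_c(v)$, a contradiction.
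\end{proof}

Call $f\in F\setminus K$ \emph{simple} if all nonzero coefficients of its divisor $\dv f$ on $Y$ are $\pm1$.

\begin{lemma}\label{principal}
Let $E$ be a finite set of closed points of $Y$, possibly empty. Let $f\in F^\times$ be regular and equal to $1$ on $E$. Then there is $f'\in F'^\times$, regular and equal to $1$ on $\Phi(E)$, such that $\dv f'=\Phi(\dv f)$.
\end{lemma}

\begin{proof}
\emph{Step 1. Reduction to simple functions.} Suppose that $|\ord_Qf|\geq2$ for a prime divisor $Q$. Note that $Q\cap E=\emptyset$. Fix a projective embedding of $Y$. Let $s$ be a general form of large degree vanishing on $Q$, and let $t$ be general among the forms of that degree that agree with $s$ on $E$. By Bertini's theorem, $g:=s/t$ is simple, equals $1$ on $E$, and has $\ord_Qg=1$. Moreover, $\dv g$ and $\dv f$ have no common component other than $Q$.

Multiplying $f$ by $g$ or by $g^{-1}$ lowers the sum of the numbers $|\ord_Pf|-1$ over the components $P$ of $\dv f$. By induction, it suffices to treat a simple $f$, the constant case being trivial.

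If $d=1$, apply Lemma \ref{pencil} with $Z=Y$ and $h=f$. The values $0$ and $\infty$ are full, so we may take for $f'$ the function $h'$, normalized by $0'=0$, $1'=1$ and $\infty'=\infty$. From now on, assume that $d\geq2$.

For $c\in K$, let $H_c$ be the support of the zero divisor of $f-c$, and let $H_\infty$ be the support of the polar divisor. Outside $B:=H_0\cap H_\infty$, which has codimension at least two, $f$ is a morphism to $\PP^1$ with fibers $H_c\setminus B$. Regard $H'_c:=\Phi(H_c)$ as a reduced divisor, and fix a projective embedding of $Y'$.

A \emph{test curve} is a smooth, geometrically connected curve $Z'$ that is cut out on $Y'$ by $d-1$ hypersurfaces and misses $\Phi(B)\cup\Sing(Y')$. Let $m(Z')$ be the product of the degrees of these hypersurfaces. By Bertini's theorem, a general complete intersection curve is a test curve and is transversal to any given reduced divisor.

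A test curve $Z'$ meets every divisor. So the curve $\Phi^{-1}(Z')$ meets $H_0$ and $H_\infty$ and misses $B$, and $f$ restricts to a finite morphism on it. Lemma \ref{pencil} yields a morphism $h_{Z'}:Z'\to\PP^1$, of degree $n(Z')$ say, such that each set $H'_c\cap Z'$ is a fiber over a rational point. We have
\begin{equation}\label{deg}
\deg(H'_c\cap Z')\leq n(Z')\quad\text{and}\quad
\deg(H'_c\cap Z')\leq m(Z')\deg H'_c.
\end{equation}
The first inequality is an equality for almost all $c$. The second is an equality when $Z'$ is transversal to $H'_c$.

\emph{Step 2. Almost all $H'_c$ have the same degree.} By adjunction, all test curves with $m(Z')=1$ have the same genus $p$. For such a curve, the Riemann--Hurwitz formula, applied to three fibers of $h_{Z'}$, gives
$$
n(Z')\leq 2p-2+\deg H'_0+\deg H'_1+\deg H'_\infty.
$$
Given $c$, we can choose $Z'$ transversal to $H'_c$, and then $\deg H'_c\leq n(Z')$. So the numbers $\deg H'_c$ have a maximum $e$.

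By \eqref{deg}, every test curve satisfies $n(Z')\leq m(Z')e$. Equality holds if $Z'$ is transversal to some $H'_c$ of degree $e$. Fixing one such curve and using \eqref{deg} again, we get $\deg H'_c=e$ for almost all $c$.

\emph{Step 3. The $H'_c$ are supports of members of one pencil.} Choose $a\neq b$ with $\deg H'_a=\deg H'_b=e$. If a test curve $Z'$ is transversal to $H'_a$ and $H'_b$, then these divisors cut out two scheme-theoretic fibers of $h_{Z'}$. So $H'_a-H'_b$ is principal on $Z'$. By Lemma \ref{known} (5), it is linearly equivalent on $Y'$ to an effective divisor, which is zero because its degree is zero. Write $H'_a-H'_b=\dv f'$. The function $f'$ defines a morphism to $\PP^1$ outside $\Phi(B)$.

On each test curve transversal to $H'_a$ and $H'_b$, the maps $f'$ and $h_{Z'}$ differ by an automorphism of $\PP^1_{K'}$. By Bertini's theorem, any two closed points outside $\Phi(B)\cup\Sing(Y')\cup H'_a\cup H'_b$ lie on such a curve. It follows that each $H'_c$ is the support of the member of the pencil $f'$ over a rational point $c'$. Composing $f'$ with an automorphism of $\PP^1_{K'}$, we arrange that $0'=0$, $1'=1$ and $\infty'=\infty$. Then $f'=1$ on $\Phi(E)$, and $f'$ has zero set $H'_0$ and polar set $H'_\infty$.

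\emph{Step 4. The function $f'$ is simple.} Let $Z\subseteq Y$ be a general complete intersection curve. It is transversal to $H_0+H_\infty$ and misses $B\cup\Sing(Y)\cup\Phi^{-1}(\Sing(Y'))$. Let $n$ be the degree of $f|_Z$. Since $f$ is simple, $\deg(H_c\cap Z)=n$ for $c=0$ and $c=\infty$, as well as for almost all $c$. By Corollary \ref{fibers} (c), the same holds for $H'_c\cap\Phi(Z)$.

Hence $f'$ has degree $n$ on $\Phi(Z)$, and it has only simple zeros and poles on the normalization of $\Phi(Z)$. Each component of $H'_0$ or $H'_\infty$ meets $\Phi(Z)$ at a regular point of $Y'$, where it has a local equation. So it occurs in $\dv f'$ with coefficient $\pm1$. Thus $\dv f'=\Phi(\dv f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
\emph{Step 1. A collineation.} Lemma \ref{principal}, applied to $\Phi$ and to $\Phi^{-1}$ with $E=\emptyset$, gives a group isomorphism
$$
\varphi:F^\times/K^\times\longrightarrow F'^\times/K'^\times,\qquad \dv\varphi(f)=\Phi(\dv f).
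$$
We regard these groups as the projective spaces of the vector spaces $F$ and $F'$.

Let $f\in F\setminus K$, and let $f'$ represent $\varphi(f)$. For almost all $c\in K^\times$, the zero divisor $H$ of $f-c$ is reduced. Fix such a $c$, and apply Lemma \ref{principal} to $f/c$ and to all finite sets of closed points of $H$ outside the poles of $f$. We find that $f'$ takes a single value $c'\in K'$ on a dense subset of $\Phi(H)$. The polar divisor of $f'-c'$ is the image of that of $f-c$. Hence
$$
\dv(f'-c')\geq\Phi(\dv(f-c))=\dv\varphi(f-c).
$$
An effective principal divisor is zero, so $f'-c'$ represents $\varphi(f-c)$.

Thus $\varphi$ sends almost all points of the line through $1$ and $f$ into the line through $1$ and $f'$. Since $\varphi$ is multiplicative, for any two distinct points $\alpha,\beta$ it sends almost all points of the line $\alpha\beta$ into the line $\varphi(\alpha)\varphi(\beta)$. If $\alpha,\beta,\gamma$ are distinct and collinear, then the lines $\varphi(\alpha)\varphi(\beta)$ and $\varphi(\alpha)\varphi(\gamma)$ share infinitely many points, so they coincide. Therefore $\varphi$ preserves collinearity, and by symmetry so does $\varphi^{-1}$.

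\emph{Step 2. The generic fibers.} By Lemma \ref{known} (6), $\varphi$ is induced by a unique semilinear bijection $\Psi:F\to F'$ with $\Psi(1)=1$. For $g\in F^\times$, the semilinear maps $f\mapsto\Psi(gf)$ and $f\mapsto\Psi(g)\Psi(f)$ induce the same collineation and agree at $1$, so they are equal. Thus $\Psi$ is a field isomorphism, and $\Psi(K)=K'$.

We have $\ord_{\Phi(Q)}\Psi(f)=\ord_Qf$ for every prime divisor $Q$ of $Y$. A local ring of a normal variety is the intersection of the valuation rings of the prime divisors through the point. So $\Psi(\cO_{Y,y})=\cO_{Y',\Phi(y)}$ for all $y\in Y$. In other words, $\Phi|_Y$ is induced by an isomorphism of schemes. We use it to identify $Y$ with $Y'$ and $K$ with $K'$.

\emph{Step 3. The closed fibers.} Let $\cG$ be the closure of the diagonal copy of $Y$ in $\cY\times_{\cO_K}\cY'$. Let $z$ be a closed point of $\cG$ over a prime $v$, with images $x\in\cY$ and $y\in\cY'$. We claim that $y=\Phi(x)$.

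Suppose not, and let $u$ be the prime below $\Phi(x)$. If $u\neq v$, choose also a closed point $z_1\in\cG$ over $u$ whose image in $\cY'$ is not $\Phi(x)$. For a large finite Galois extension $L_v/K_v$, the $L_v$-points of the smooth locus of $Y$ that specialize to $z$ form a nonempty, open, Galois stable set. The same holds for $z_1$ and $u$. By Lemma \ref{known} (4), there is a closed point $P\in Y$ whose closure in $\cG$ meets the fiber over $v$ exactly in $z$ and, if $u\neq v$, meets the fiber over $u$ exactly in $z_1$.

The closure of $P$ in $\cY$ then contains $x$, while its closure in $\cY'$ does not contain $\Phi(x)$. This is impossible, because $\Phi$ maps the first closure onto the second. The claim is proved.

Consequently the proper birational projections from $\cG$ to $\cY$ and to $\cY'$ have finite fibers over all closed points. So they are finite and, by normality, they are isomorphisms. The resulting isomorphism $\cY\to\cY'$ agrees with $\Phi$ on closed points. It therefore agrees with $\Phi$ everywhere, since an irreducible closed set is determined by its closed points.

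\emph{Step 4. Uniqueness.} Let an automorphism of $\cY$ fix every point, and let $\Psi$ be the induced automorphism of $F$. For $f\in F^\times$, the functions $f$ and $\Psi(f)$ have the same divisor on $Y$, so $\Psi(f)=c_ff$ with $c_f\in K^\times$. If $f\notin K$, the equation $c_ff+1=c_{f+1}(f+1)$ forces $c_f=1$. Since $F\setminus K$ generates $F$, the automorphism is the identity.
\end{proof}

\begin{corollary}
\begin{enumerate}
\item[(a)] For $n\geq1$, the group of order automorphisms of $\PP^n_\ZZ$ is $\mathrm{PGL}_{n+1}(\ZZ)$.
\item[(b)] For number fields $K$ and $L$, the projective lines over $\cO_K$ and $\cO_L$ are order-isomorphic if and only if $K\cong L$.
\item[(c)] Any two nonempty affine open subsets of normal arithmetic surfaces are homeomorphic, while the surfaces themselves are homeomorphic only if they are isomorphic.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) and (b) follow from Theorem \ref{rigid}, since the automorphism group of the scheme $\PP^n_\ZZ$ is $\mathrm{PGL}_{n+1}(\ZZ)$ and the ring of global functions on $\PP^1_{\cO_K}$ is $\cO_K$. Statement (c) combines Theorems \ref{conj} and \ref{rigid}.
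\end{proof}

Theorem \ref{rigid} fails in dimension one, where all the spaces $\Spec(\cO_K)$ are homeomorphic. It also fails without normality, as the normalization of a cuspidal cubic over $\ZZ$ shows, and without projectivity, by Theorem \ref{conj}. Finally, our argument uses the closed fibers in an essential way. It does not decide whether a surface over a number field is determined by its own topology, without a model over $\ZZ$.

\begin{thebibliography}{99}

\bibitem{ar} M. Arnavut, \emph{The projective line over the integers}, Arab. J. Sci. Eng. Sect. C Theme Issues 26 (2001), 31--44.

\bibitem{baer} R. Baer, Linear Algebra and Projective Geometry, Academic Press, New York, 1952.

\bibitem{bog} F.A. Bogomolov, \emph{Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques}, C. R. Acad. Sci. Paris S\'er. A-B 290 (1980), A701--A703.

\bibitem{bt} F. Bogomolov and Yu. Tschinkel, \emph{Reconstruction of function fields}, Geom. Funct. Anal. 18 (2008), 400--462.

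\bibitem{ce} E. Celikbas and C. Eubanks-Turner, \emph{The projective line over the integers}, in ``Progress in Commutative Algebra 2'', de Gruyter, Berlin, 2012.

\bibitem{cf} G.W. Chang and M. Fontana, \emph{Uppers to zero and semistar operations in polynomial rings}, J. Algebra 318 (2007), 484--493.

\bibitem{ch} F. Charles, \emph{Arithmetic ampleness and an arithmetic Bertini theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 54 (2021), 1541--1590.

\bibitem{chev} C. Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan 3 (1951), 36--44.

\bibitem{gll} O. Gabber, Q. Liu, and D. Lorenzini, \emph{Hypersurfaces in projective schemes and a moving lemma}, Duke Math. J. 164 (2015), 1187--1270.

\bibitem{sga} A. Grothendieck, Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2), North-Holland, Amsterdam, 1968.

\bibitem{klos} J. Koll\'ar, M. Lieblich, M. Olsson, and W. Sawin, What Determines an Algebraic Variety?, Ann. of Math. Stud. 216, Princeton University Press, 2023.

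\bibitem{lang} S. Lang, Fundamentals of Diophantine Geometry, Springer, New York, 1983.

\bibitem{lw97} A. Li and S. Wiegand, \emph{The polynomial behavior of prime ideals in polynomial rings and the projective line over $\ZZ$}, in ``Factorization in Integral Domains'', Lecture Notes in Pure and Appl. Math. 189, Marcel Dekker, 1997, 383--400.

\bibitem{lw98} A. Li and S. Wiegand, \emph{Prime ideals in two-dimensional domains over the integers}, J. Pure Appl. Algebra 130 (1998), 313--324.

\bibitem{mb} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem}, I and II, Ann. Sci. \'Ecole Norm. Sup. (4) 22 (1989), 161--179 and 181--194.

\bibitem{sw} A.S. Saydam and S. Wiegand, \emph{Prime ideals in birational extensions of two-dimensional domains over orders}, J. Pure Appl. Algebra 201 (2005), 142--153.

\bibitem{serre} J.-P. Serre, \emph{Sur les groupes de congruence des vari\'et\'es ab\'eliennes}, I and II, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964), 3--20, and 35 (1971), 731--737.

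\bibitem{w78} R. Wiegand, \emph{Homeomorphisms of affine surfaces over a finite field}, J. London Math. Soc. (2) 18 (1978), 28--32.

\bibitem{w86} R. Wiegand, \emph{The prime spectrum of a two-dimensional affine domain}, J. Pure Appl. Algebra 40 (1986), 209--214.

\bibitem{ww} R. Wiegand and S. Wiegand, \emph{Prime ideals in Noetherian rings: a survey}, in ``Ring and Module Theory'', Trends Math., Birkh\"auser, Basel, 2010, 175--193.

\end{thebibliography}

\end{document}
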